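\documentclass[a4paper, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm, enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ud}{\mathrm{d}}
\DeclareMathOperator{\Dec}{Dec}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\hgt}{ht}

\title[Resolvent estimates on the torus]{Uniform Resolvent Estimates on the Torus via Decoupling and Kloosterman Sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
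The resolvent $(\Delta+(\lambda+i\mu)^2)^{-1}$ on $\T^n$, $n\geq 4$, is shown to be uniformly bounded from $L^{\frac{2n}{n+2}}$ to $L^{\frac{2n}{n-2}}$ for $|\mu|\geq\lambda^{-\beta}$ whenever $\beta<1-\frac{n-1}{(n+1)(n-2)}$. This improves results of Hickman and of Germain, Rydin Myerson and Pezzi, and the exponent tends to the conjectured value $1$ as $n\to\infty$. The proof combines a decoupling inequality for caps near rational hyperplanes with the circle method.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns a question of Dos Santos Ferreira, Kenig and Salo~\cite{DKS}, which was motivated by the euclidean estimates of Kenig, Ruiz and Sogge~\cite{KRS}. Given a closed Riemannian manifold $(M,g)$ of dimension $n\geq 3$, they asked over which sets of $z\in\C$ the inequality
\begin{equation}\label{resolvent}
\|u\|_{L^{\frac{2n}{n-2}}(M)}\leq C\|(\Delta_g+z)u\|_{L^{\frac{2n}{n+2}}(M)}
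\end{equation}
holds with a single constant $C$. Such a set must avoid the spectrum of $-\Delta_g$, and the issue is how closely it may approach it. Progress is measured by the regions
\begin{equation*}
\cR_\beta:=\big\{z=(\lambda+i\mu)^2:\lambda,\mu\in\R,\ \lambda\geq 1,\ |\mu|\geq\lambda^{-\beta}\big\},
\end{equation*}
which grow with $\beta$. Only the torus $\T^n:=\R^n/\Z^n$ is studied here.

\begin{theorem}\label{main theorem}
Let $n\geq 4$ and
\begin{equation*}
0\leq\beta<\beta_n:=1-\frac{n-1}{(n+1)(n-2)}.
\end{equation*}
Then
\begin{equation*}
\|u\|_{L^{\frac{2n}{n-2}}(\T^n)}\leq C_\beta\|(\Delta_{\T^n}+z)u\|_{L^{\frac{2n}{n+2}}(\T^n)}\qquad\textrm{for all $z\in\cR_\beta$.}
\end{equation*}
\end{theorem}

The earlier results are as follows. Uniformity in $\cR_0$ is due to Shen~\cite{Shen} for the torus and to~\cite{DKS} for general manifolds. Bourgain, Shao, Sogge and Yao~\cite{BSSY} showed that no positive exponent is possible on the sphere, and obtained one of size roughly $2/n$ on $\T^n$. Hickman~\cite{Hickman} used $\ell^2$-decoupling to reach every $\beta<\frac13+\frac{n}{3(21n^2-n-24)}$. Germain and Rydin Myerson~\cite[\S1.3]{GM} obtained the corresponding spectral projection bound, up to a factor $\lambda^\varepsilon$, for $\beta\leq\frac{3n-4}{5n-4}$, and for $\beta<\frac12$ when $n=3$. Together with Pezzi~\cite{GMP}, they later showed how to remove such factors. These last two papers treat all flat tori, whereas the present argument uses the arithmetic of $\Z^n$. Table~\ref{table} compares the exponents.

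\begin{table}[ht]
\centering
\begin{tabular}{l|ccccc}
$n$ & $4$ & $5$ & $6$ & $10$ & $\to\infty$\\ \hline
Hickman~\cite{Hickman} & $0.338$ & $0.337$ & $0.336$ & $0.335$ & $1/3$\\
Germain--Rydin Myerson~\cite{GM} & $0.500$ & $0.524$ & $0.538$ & $0.565$ & $3/5$\\
Theorem~\ref{main theorem} & $0.700$ & $0.778$ & $0.821$ & $0.898$ & $1$
\end{tabular}
\medskip
\caption{Successive exponents, to three decimal places.}
\label{table}
\end{table}

The expected answer is the following.

\begin{conjecture}[\cite{Hickman}]\label{conjecture}
For $n\geq 3$ and every $\beta<1$, the estimate \eqref{resolvent} holds on $\T^n$ uniformly for $z\in\cR_\beta$.
\end{conjecture}

Theorem~\ref{main theorem} does not settle this conjecture in any fixed dimension, and nothing new is obtained for $n=3$. The remaining gap is essentially that in the bounds of Bourgain and Demeter~\cite{BD2015} for the discrete restriction problem of~\cite{Bourgain1993}. Indeed, by Theorem~\ref{equivalence} below, uniformity in $\cR_\beta$ implies that $L^2$-normalised eigenfunctions of frequency $\lambda$ are $O(\lambda^{(1-\beta)/2})$ in $L^{\frac{2n}{n-2}}$, while the results of~\cite{BD2015} give $O_\varepsilon(\lambda^{\frac1{2n}+\varepsilon})$. Any exponent above $1-\frac1n$ would therefore improve those results, and
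\begin{equation*}
\beta_n=1-\frac1n-\frac{2}{n(n+1)(n-2)}.
\end{equation*}

As in~\cite{BSSY, Hickman}, the theorem is deduced from a bound for the projector onto a thin spherical shell. One has to control the $L^2$ mass which a function with frequencies in the shell can place on a set $E\subseteq\T^n$, and the method depends on the size of $E$.

For large sets the tool is decoupling. Following~\cite{GM}, caps are sorted by the number of lattice points they contain. In~\cite{GM} the crowded caps are then counted. Here they are instead decoupled directly at the exponent $\frac{2n}{n-2}$, using the fact that they lie near rational hyperplanes (Lemma~\ref{hyperplane lemma}). Caps near a union of hyperplanes also appear, at subcritical exponents, in recent work of Wan and Yang~\cite{WY}.

For sets of measure below about $\lambda^{-n/2}$ the tool is the circle method. Its use for toral eigenfunctions goes back to~\cite{Bourgain1993}, and Kloosterman sums were applied to the relevant kernel in~\cite{Magyar, BD2013}; see also~\cite{Pezzi}. A uniform bound for each piece of the kernel is not enough to reach the exponent $\frac{2n}{n-2}$. The additional ingredients are an estimate for the overlap of pieces with different moduli (Lemma~\ref{overlap lemma}) and an average over the spheres which make up the shell.

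The remaining sections are organised as follows:
\begin{itemize}
\item In \S\ref{projection section} Theorem~\ref{main theorem} is reduced to one estimate for large sets and one for small sets.
\item In \S\ref{decoupling section} the estimate for large sets is proved.
\item In \S\ref{circle section} the estimate for small sets is proved.
\end{itemize}

\begin{notation}
The parameter $\lambda$ is always large. Constants implicit in $\lesssim$, $\sim$ and $O(\cdot)$ may depend on $n$ and on fixed exponents. The notation $A\lessapprox B$ means that $A\leq C_\varepsilon\lambda^\varepsilon B$ for all $\varepsilon>0$, and a quantity is \emph{negligible} if it is $O_A(\lambda^{-A})$ for all $A$. Write $e(t):=e^{2\pi it}$, $p_0:=\frac{2(n+1)}{n-1}$ and $p_1:=\frac{2n}{n-2}$. The operator on $\T^n$ with Fourier multiplier $m$ is $m(D)$, and $\chi_E$ is the indicator function of $E$. Fix an even function $\zeta\in C_c^\infty(-2,2)$ which equals $1$ on $[-1,1]$. The bound $O_\varepsilon(|j|^\varepsilon)$ for the number of divisors of an integer $j\neq0$ is used without comment.
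\end{notation}

\section{Spectral projections}\label{projection section}

\subsection*{Reduction to a projector}
Let $h_n:=1-\beta_n$, and note that $h_n<\frac2{n+1}$ for $n\geq4$. Since the regions are nested, it suffices to treat $\beta=1-h$ where
\begin{equation*}
h_n<h<\frac{2}{n+1}.
\end{equation*}
Fix such an $h$ for the rest of the article and define
\begin{equation*}
H:=\lambda^h,\qquad\cA_\lambda:=\big\{k\in\Z^n:\big||k|^2-\lambda^2\big|\leq H\big\},\qquad P_\lambda:=\chi_{\cA_\lambda}(D).
\end{equation*}
The shell $\cA_\lambda$ has width $\sim\lambda^{-\beta}$. The classical bound for representations by sums of squares gives $\#\cA_\lambda\lessapprox H\lambda^{n-2}$. The following is a case of~\cite[Theorem 1.3]{BSSY}; see also~\cite[\S2]{Hickman}.

\begin{theorem}[\cite{BSSY}]\label{equivalence}
The estimate \eqref{resolvent} holds on $\T^n$ uniformly for $z\in\cR_{1-h}$ if and only if $\|P_\lambda\|_{p_1'\to p_1}\lesssim H$ for all large $\lambda$.
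\end{theorem}

\subsection*{Concentration on measurable sets}
For measurable $E\subseteq\T^n$ let
\begin{equation*}
M(E):=\sup_{\|f\|_2=1}\|P_\lambda f\|_{L^2(E)}^2,\qquad Y=Y(E):=\lambda^2|E|^{2/n}.
\end{equation*}
The desired projection bound corresponds to $M(E)\lesssim H|E|^{2/n}=H\lambda^{-2}Y$. The next two propositions give slightly more than this.

\begin{proposition}[Large sets]\label{large sets}
For all $E$ and all $K\geq1$,
\begin{equation*}
M(E)\lessapprox(K|E|)^{\frac2{n+1}}+K^{-\frac{2}{n(n-1)}}H|E|^{\frac2n}.
\end{equation*}
\end{proposition}

\begin{proposition}[Small sets]\label{small sets}
For every $\kappa>0$ there exists $\eta>0$ such that
\begin{equation}\label{concentration}
M(E)\lessapprox H\lambda^{-2}Y^{1-\eta}
\end{equation}
whenever $1\leq Y\leq\lambda^{\frac{n-3}{n-2}-\kappa}$.
\end{proposition}

Assuming these for now, one obtains an almost sharp estimate at an exponent strictly below $p_1$.

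\begin{lemma}\label{subcritical}
There exists $p_0<p<p_1$ such that $\|P_\lambda\|_{2\to p}^2\lessapprox H\lambda^{n-2-2n/p}$.
\end{lemma}

\begin{proof}
Let $\kappa:=(h-h_n)/3$. If $Y\geq\lambda^{\frac{n-3}{n-2}-\kappa}$, then
\begin{equation*}
|E|^{\frac2{n+1}}=(\lambda^2/Y)^{\frac1{n+1}}|E|^{\frac2n}\leq\lambda^{h_n+\kappa}|E|^{\frac2n};
\end{equation*}
this is the computation which determines $\beta_n$. For such sets Proposition~\ref{large sets} with $K=\lambda^\kappa$ gives $M(E)\lessapprox\lambda^{-c}H\lambda^{-2}Y$ with $c=\frac{2\kappa}{n(n-1)}$. Since $Y\leq\lambda^2$, this and Proposition~\ref{small sets} show that \eqref{concentration} holds for all $E$ with $|E|\geq\lambda^{-n}$, provided $\eta$ is small.

Define $p$ by $1-\frac2p=\frac{2(1-\eta)}n$, so that $p_0<p<p_1$ for small $\eta$. Let $\|f\|_2=1$ and let $F$ be the decreasing rearrangement of $|P_\lambda f|$. Applying \eqref{concentration} to sets of measure $t$ gives
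\begin{equation*}
F(t)^2\lessapprox H\lambda^{n-2-2n/p}\max\{t,\lambda^{-n}\}^{-2/p}
\end{equation*}
for $\lambda^{-n}\leq t\leq1$. For smaller $t$ the same bound follows from $F^2\leq\#\cA_\lambda$. Now integrate $F^p$, which costs only a logarithm.
\end{proof}

\subsection*{Removal of the $\varepsilon$-loss}
The multiplier is split as in~\cite{BSSY,Hickman}, except that the Schr\"odinger time variable is used.

\begin{proof}[Proof (of Theorem~\ref{main theorem})]
Choose a Schwartz function $\psi\geq\chi_{[-1,1]}$ with $\hat\psi$ supported in $[-1,1]$, and let $m(k):=\psi\big((|k|^2-\lambda^2)/H\big)$. By Theorem~\ref{equivalence} and $T^*T$, it suffices to show $\|m(D)\|_{p_1'\to p_1}\lesssim H$. Write $m=m_0+m_1$, where
\begin{equation*}
m_0(k):=H\int_\R\zeta(\lambda t)\hat\psi(Ht)e\big(t(|k|^2-\lambda^2)\big)\,\ud t.
\end{equation*}
Integration by parts gives $|m_0(k)|\lesssim_AH\lambda^{-1}(1+||k|-\lambda|)^{-A}$. Summing Sogge's estimate~\cite{Sogge} over shells of unit width,
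\begin{equation}\label{local part}
\|m_0(D)\|_{r'\to r}\lesssim H\lambda^{n-2-2n/r}\qquad\textrm{for $r\geq p_0$.}
\end{equation}
For $r=p_1$ this is the required bound.

Let $p$ be as in Lemma~\ref{subcritical}. Cover the region $||k|^2-\lambda^2|\leq\lambda$ by boundedly overlapping shells $\cA_{\lambda'}$ with $\lambda'\sim\lambda$; the rest of $m$ is negligible. The lemma and the decay of $\psi$ give $\|m(D)\|_{p'\to p}\lessapprox H\lambda^{n-2-2n/p}$. By \eqref{local part}, therefore,
\begin{equation}\label{global part}
\|m_1(D)\|_{p'\to p}\lessapprox H\lambda^{n-2-2n/p}.
\end{equation}

Up to a negligible error, the kernel of $m_1(D)$ at $x$ is bounded by a constant multiple of
\begin{equation*}
H\int_{\lambda^{-1}\leq|t|\leq H^{-1}}\prod_{i=1}^n\Big|\sum_{l\in\Z}\zeta\Big(\frac l{2\lambda}\Big)e(lx_i+l^2t)\Big|\,\ud t.
\end{equation*}
By Dirichlet's theorem, each $t$ satisfies $|t-a/q|<(q\lambda)^{-1}$ for a reduced fraction with $q\leq\lambda$. The range of integration forces $0<|a|\leq2q/H$. By Weyl's inequality in the form~\cite[Lemma 3.18]{BourgainGAFA}, each factor is $O\big(\lambda q^{-1/2}(1+\lambda^2|t-a/q|)^{-1/2}\big)$. Since $n\geq4$,
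\begin{equation*}
\|m_1(D)\|_{1\to\infty}\lesssim H\sum_{q\leq\lambda}\frac qH\,\lambda^{n-2}q^{-n/2}\lessapprox\lambda^{n-2}.
\end{equation*}
Interpolation with \eqref{global part} yields $\|m_1(D)\|_{p_1'\to p_1}\lessapprox H^{p/p_1}$. This is $O(H)$, because $p<p_1$ and $H=\lambda^h$.
\end{proof}

\section{Large sets via $\ell^2$-decoupling}\label{decoupling section}

This section proves Proposition~\ref{large sets}. By symmetry and the triangle inequality, it suffices to consider functions $f$ with frequencies in
\begin{equation*}
\cA^+:=\{k\in\cA_\lambda:k_n=\max_i|k_i|\}.
\end{equation*}
For $k=(k',k_n)\in\cA^+$ let $u(k):=k'/k_n$. A \emph{cube} will mean a dyadic cube $\tau\subseteq[-2,2)^{n-1}$ of side $r_\tau\leq1$, and $f_\tau$ is the part of $f$ with frequencies satisfying $u(k)\in\tau$. Fix a dyadic number $r\sim H^{1/2}/\lambda$, so that $\lambda^{-1}\cA^+$ lies within $O(r^2)$ of the unit sphere. Cubes of side $r$ are denoted by $\theta$.

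\subsection*{Forms of the decoupling theorem}
Given a family $\cT$ of cubes of equal side, let $\Dec_p(\cT)$ be the least constant such that, for all $f$ as above,
\begin{equation*}
\Big\|\sum_{\tau\in\cT}f_\tau\Big\|_{L^p(\T^n)}\leq\Dec_p(\cT)\Big(\sum_{\tau\in\cT}\|f_\tau\|_{L^p(\T^n)}^2\Big)^{1/2}.
\end{equation*}

\begin{theorem}[Bourgain--Demeter~\cite{BD2015}]\label{decoupling}
Let $\cT$ consist of cubes of side $\rho\geq r$.
\begin{enumerate}[i)]
\item $\Dec_{p_0}(\cT)\lessapprox1$.
\item If the cubes lie in a cube of side $J\rho$, then $\Dec_{p_1}(\cT)\lessapprox J^{1/n}$.
\item If the cubes lie within $O(\rho)$ of an affine hyperplane in $\R^{n-1}$, then $\Dec_{p_1}(\cT)\lessapprox1$.
\end{enumerate}
\end{theorem}

These are standard consequences of~\cite[Theorem 1.1]{BD2015}. One passes to $\R^n$ by multiplying by a Schwartz function with very small Fourier support. Part ii) follows by parabolic rescaling, since $\frac{n-1}2-\frac{n+1}{p_1}=\frac1n$. In part iii) the points $k/\lambda$ lie within $O(\rho)$ of a hyperplane $W$ through the origin. Their orthogonal projections to $W$ lie within $O(\rho^2)$ of the unit sphere of $W$, and the cubes give boundedly overlapping $O(\rho)$-caps there. One then applies the theorem in dimension $n-1$, where $p_1$ is the critical exponent, on each translate of $W$.

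Using iii) at scale $J\rho\leq1$ and then ii), one sees that
\begin{equation}\label{slab}
\Dec_{p_1}(\cT)\lessapprox J^{1/n}\quad\textrm{if the cubes lie within $O(J\rho)$ of an affine hyperplane.}
\end{equation}

\subsection*{Caps near rational hyperplanes}
To a cube $\tau$ with centre $c_\tau$ associate the norm
\begin{equation*}
\|v\|_\tau:=r_\tau^{-1}\sup_{u\in\tau}|v\cdot(u,1)|=r_\tau^{-1}|v\cdot(c_\tau,1)|+\tfrac12|v'|_1,\qquad v=(v',v_n)\in\R^n,
\end{equation*}
where $|\cdot|_1$ is the $\ell^1$ norm. If $\tau'\subseteq\tau$, then the two suprema differ by at most $(r_\tau-r_{\tau'})|v'|_1$, and $|v'|_1\leq2\|v\|_{\tau'}$. Hence
\begin{equation}\label{norms}
\tfrac12\|v\|_\tau\leq\|v\|_{\tau'}\leq(r_\tau/r_{\tau'})\|v\|_\tau.
\end{equation}
For $s\geq1$ let $\Theta_s$ be the family of those $\theta$ for which $\|v\|_\theta\leq s$ for some $v\in\Z^n\setminus\{0\}$.

\begin{lemma}\label{hyperplane lemma}
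For all $s\geq1$, $\Dec_{p_1}(\Theta_s)\lessapprox s$.
\end{lemma}

\begin{proof}
Fix $L\in\N$ and choose dyadic scales $1=r_0>r_1>\dots>r_L=r$ with $r_i/r_{i+1}\leq B:=2r^{-1/L}$. Put $s_*:=2Bs$ and
\begin{equation*}
\nu(\tau):=\#\{v\in\Z^n:\|v\|_\tau\leq s_*\}.
\end{equation*}
It will be shown by downward induction on $i$ that every cube $\tau$ of side $r_i$ satisfies
\begin{equation}\label{induction}
\Dec_{p_1}\big(\{\theta\in\Theta_s:\theta\subseteq\tau\}\big)\lessapprox_L\nu(\tau)^{1/n}.
\end{equation}
For unit cubes $\|v\|_\tau\sim|v|$, so $\nu(\tau)^{1/n}\lesssim Bs\lesssim\lambda^{1/L}s$. As $L$ is arbitrary, the lemma follows from \eqref{induction}.

The case $i=L$ is trivial, since $\nu\geq1$. Let $i<L$ and suppose that $\tau$ contains a member of $\Theta_s$. By \eqref{norms}, one may fix $v\in\Z^n\setminus\{0\}$ with $\|v\|_\tau\leq2s$. For each cube $\tau'\subseteq\tau$ of side $r_{i+1}$, let $J(\tau')$ be the least dyadic number $J\geq1$ with $\|v\|_{\tau'}\leq J\|v\|_\tau$. By \eqref{norms},
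\begin{equation*}
J(\tau')\leq r_i/r_{i+1}\qquad\textrm{and}\qquad\tfrac12J(\tau')\|v\|_\tau\leq\|v\|_{\tau'}\leq s_*.
\end{equation*}
Let $\cT_J$ be the family of cubes $\tau'$ with $J(\tau')=J$. The point is that the cost of decoupling $\cT_J$ is matched by a drop in $\nu$:
\begin{equation}\label{balance}
\Dec_{p_1}(\cT_J)\lessapprox J^{1/n}\qquad\textrm{and}\qquad\nu(\tau')\lesssim\nu(\tau)/J\quad\textrm{for $\tau'\in\cT_J$.}
\end{equation}
There are $O(\log\lambda)$ values of $J$, so \eqref{balance} closes the induction.

If $J\geq r_i/(2r_{i+1})$, the first bound in \eqref{balance} follows from Theorem~\ref{decoupling} ii). Otherwise, on any $\tau'\in\cT_J$ the affine function $\ell(u):=v\cdot(u,1)$ satisfies
\begin{equation*}
|\ell|\leq Jr_{i+1}\|v\|_\tau\leq\tfrac12\sup_\tau|\ell|.
\end{equation*}
If $\cT_J$ is non-empty, the oscillation $r_i|v'|_1$ of $\ell$ on $\tau$ is therefore at least $\frac12r_i\|v\|_\tau$. It follows that the cubes of $\cT_J$ lie within $O(Jr_{i+1})$ of $\{\ell=0\}$, and \eqref{slab} applies.

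For the second bound, consider a coset of $\Z v$ in $\Z^n$ which meets $\{\|\cdot\|_{\tau'}\leq s_*\}$. It does so in at most $3s_*/\|v\|_{\tau'}$ points. By \eqref{norms}, it meets $\{\|\cdot\|_\tau\leq3s_*\}$ in at least $s_*/\|v\|_\tau$ points. Thus
\begin{equation*}
\nu(\tau')\leq6J^{-1}\#\{w\in\Z^n:\|w\|_\tau\leq3s_*\}.
\end{equation*}
A ball of radius $3s_*$ in any norm is covered by $O(1)$ balls of radius $s_*/2$. For the norm $\|\cdot\|_\tau$, each of these contains at most $\nu(\tau)$ lattice points. This proves \eqref{balance}.
\end{proof}

Let $N_\theta:=\#\{k\in\cA^+:u(k)\in\theta\}$.

\begin{lemma}\label{crowded}
If $N_\theta>K\geq1$, then $\theta\in\Theta_s$ for $s=CH^{1/2}K^{-\frac1{n-1}}$, where $C$ depends only on $n$.
\end{lemma}

\begin{proof}
Suppose $k$ and $k+v$ are counted by $N_\theta$. Then $|v|\lesssim H^{1/2}$ and $|2k\cdot v+|v|^2|\leq2H$. Hence $|v\cdot(u(k),1)|\lesssim H/\lambda\sim rH^{1/2}$, and so $\|v\|_\theta\lesssim H^{1/2}$. A ball of this radius in the norm $\|\cdot\|_\theta$ has volume
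\begin{equation*}
O(rH^{n/2})=O\big(\lambda^{h(n+1)/2-1}\big)=o(1),
\end{equation*}
so the vectors $v$ cannot span $\R^n$. The $N_\theta$ points therefore lie in an affine hyperplane. By volume packing within that hyperplane, two of them are at distance $O(H^{1/2}K^{-1/(n-1)})$ in the norm $\|\cdot\|_\theta$. Non-zero integer vectors have norm at least $1/2$, so $s\geq1$ if $C$ is large.
\end{proof}

\begin{proof}[Proof (of Proposition~\ref{large sets})]
Let $\|f\|_2=1$. Write $f=f^\flat+\sum_{i\geq0}f^i$, where $f^\flat$ is the sum of the $f_\theta$ with $N_\theta\leq K$ and $f^i$ is the sum of those with $2^iK<N_\theta\leq2^{i+1}K$. Recall that $\|f_\theta\|_p\leq N_\theta^{1/2-1/p}\|f_\theta\|_2$ for $p\geq2$. Theorem~\ref{decoupling} i) gives $\|f^\flat\|_{p_0}\lessapprox K^{\frac1{n+1}}$, while Lemmas~\ref{hyperplane lemma} and~\ref{crowded} give
\begin{equation*}
\|f^i\|_{p_1}\lessapprox H^{1/2}(2^iK)^{-\frac1{n-1}}(2^iK)^{\frac1n}=H^{1/2}(2^iK)^{-\frac1{n(n-1)}}.
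\end{equation*}
Sum in $i$ and apply H\"older's inequality on $E$.
\end{proof}

\section{Small sets via Kloosterman sum estimates}\label{circle section}

This section proves Proposition~\ref{small sets}. The letter $N$ always runs over the integers with $|N-\lambda^2|\leq H$. Greatest common divisors are written $(a,b)$. The Ramanujan sum $c_q(j):=\sum^*_{a\bmod q}e(aj/q)$, where the star restricts to $(a,q)=1$, satisfies $|c_q(j)|\leq(q,j)$.

\subsection*{Decomposition of the projector}
The decomposition comes from the $\delta$-method of Duke, Friedlander and Iwaniec~\cite{DFI}; see also~\cite{HB}. Choose a smooth function $w$ supported in $[\lambda,2\lambda]$ with $\sum_dw(d)=1$ and $|w^{(i)}|\lesssim_i\lambda^{-1-i}$. For $j\in\Z$ one has $\chi_{\{0\}}(j)=\sum_{d\mid j}\big(w(d)-w(|j|/d)\big)$. Detecting the condition $d\mid j$ with additive characters gives
\begin{equation*}
\chi_{\{0\}}(j)=\sum_{q\geq1}c_q(j)\omega_q(j),\qquad\omega_q(t):=\sum_{l\geq1}\frac1{ql}\Big(w(ql)-w\Big(\frac{|t|}{ql}\Big)\Big).
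\end{equation*}
For $|t|\leq2\lambda^2$ the function $\omega_q$ vanishes unless $q\leq2\lambda$, and
\begin{equation}\label{omega}
|\omega_q^{(i)}(t)|\lesssim_i(q\lambda)^{-1-i}\quad(i\geq0),\qquad|\omega_q(t)|\lesssim|t|^{-1}.
\end{equation}
The first bound follows by estimating termwise. For the second, compare both sums over $l$ with their common integral $q^{-1}\int w(y)y^{-1}\,\ud y$. The errors are at most the total variations of the summands, which are $O(\lambda^{-2})$ and $O(|t|^{-1})$.

Define $\phi_{N,q}$ on $\R^n$ by $\hat\phi_{N,q}(\xi):=\zeta\big(4(|\xi|/\lambda-1)\big)\omega_q(|\xi|^2-N)$, so that
\begin{equation*}
\chi_{\cA_\lambda}(k)=\sum_N\sum_{q\leq2\lambda}c_q(|k|^2-N)\hat\phi_{N,q}(k).
\end{equation*}
For dyadic $R\geq1$, let $\phi_{N,q,R}(y)$ be the product of $\phi_{N,q}(y)$ with $\zeta(\lambda|y|)$ if $R=1$, and with $\zeta(\lambda|y|/R)-\zeta(2\lambda|y|/R)$ if $R>1$. These functions sum to $\phi_{N,q}$ and satisfy
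\begin{align}
\label{space bound}
|\phi_{N,q,R}(y)|&\lessapprox\lambda^{n-2}R^{-\frac{n-1}2}(1+qR/\lambda)^{-2n}\chi_{B(0,2R/\lambda)}(y),\\
\label{frequency bound}
|\hat\phi_{N,q,R}(\xi)|&\lessapprox R\lambda^{-2}(1+|\xi|/\lambda)^{-1}.
\end{align}
Indeed, by \eqref{omega}, $\hat\phi_{N,q}$ is a superposition of normalised surface measures on spheres of radii $\sim\lambda$, with total variation $O(\lambda^{n-2}\log\lambda)$. The Fourier decay of these measures gives \eqref{space bound} without the factor $(1+qR/\lambda)^{-2n}$. That factor may be inserted because the derivative bounds in \eqref{omega} give $|\phi_{N,q}(y)|\lesssim_A\lambda^n(q|y|)^{-A}$ for all $A$. This decay also makes the terms with $qR>\lambda^2$ negligible, and they are discarded. Finally, each of the measures gives mass $O((t/\lambda)^{n-1})$ to a ball of radius $t$. Convolving with the Fourier transform of the cutoff, which is $O_A\big((R/\lambda)^n(1+R|\xi|/\lambda)^{-A}\big)$, gives \eqref{frequency bound}.

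For $b\in\Z^n/q\Z^n$ let
\begin{equation*}
S(q,b,N):=q^{-n}\sum_{v\in\Z^n/q\Z^n}c_q(|v|^2-N)e(v\cdot b/q).
\end{equation*}
These sums obey the classical estimate
\begin{equation}\label{Kloosterman}
|S(q,b,N)|\lesssim_\varepsilon q^{-\frac{n-1}2+\varepsilon}(q,N)^{1/2}.
\end{equation}
To recall why, note that multiplicativity reduces matters to prime powers $q$, and one may assume $q\geq8$. After the Gauss sums in $v$ are evaluated, $S(q,b,N)$ either vanishes or equals $q^{-n/2}\sum^*_a\gamma(a)e\big(-(aN+\bar ac)/q\big)$ for some integer $c$. For odd $q$ the weight $\gamma$ is a bounded multiple of a power of the Legendre symbol. For even $q$ it is a bounded function of $a$ modulo $8$, which can be expanded in additive characters. The Weil and Sali\'e bounds~\cite[Corollary 11.12 and \S12.3]{IK} then give \eqref{Kloosterman}.

Let $T_{N,q,R,b}$ be the operator on $\T^n$ with multiplier
\begin{equation*}
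S(q,b,N)e(-b\cdot k/q)\hat\phi_{N,q,R}(k).
\end{equation*}
Its kernel is the periodisation of $S(q,b,N)\phi_{N,q,R}(x-b/q)$. The sum of these operators over $b$ has multiplier $c_q(|k|^2-N)\hat\phi_{N,q,R}(k)$. Thus $P_\lambda=\sum T_{N,q,R,b}$ up to a negligible error.

Fix $E$ as in Proposition~\ref{small sets} and a function $g$ supported in $E$ with $\|g\|_2=1$. Then
\begin{equation}\label{L1}
|\hat g(0)|^2\leq\|g\|_1^2\leq|E|=\lambda^{-n}Y^{n/2}\leq\lambda^{-1}.
\end{equation}
Let $\eta>0$ be sufficiently small in terms of $n$ and $\kappa$, and put
\begin{equation*}
Z_0:=Y^{1-\eta},\qquad Z_1:=Y^{\frac n{n-1}},\qquad Z_2:=Y^{\frac12+n\eta}.
\end{equation*}
Since $1\leq Y\leq\lambda^{\frac{n-3}{n-2}}$ and $\frac{n-3}{(n-1)(n-2)}<h_n$, these parameters satisfy
\begin{equation}\label{parameters}
Z_0\leq Z_1\leq\lambda^{1-\frac2{(n-1)(n-2)}},\qquad Z_1+HZ_2^{3/2}+H^{1/2}Z_2^2\lesssim HZ_0.
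\end{equation}
Let $\den(b/q)$ be the least $d\in\N$ with $db/q\in\Z^n$. Group the operators $T_{N,q,R,b}$ into five sums:
\begin{align*}
T_1&:\quad(q,N)\leq H^2,\quad qR\leq Z_0;\\
T_2&:\quad(q,N)>H^2,\quad qR\leq Z_1;\\
T_3&:\quad(q,N)>H^2,\quad qR>Z_1;\\
T_4&:\quad(q,N)\leq H^2,\quad qR>Z_0,\quad R\den(b/q)\leq Z_2;\\
T_5&:\quad(q,N)\leq H^2,\quad qR>Z_0,\quad R\den(b/q)>Z_2.
\end{align*}

\begin{lemma}\label{five pieces}
For $1\leq i\leq5$,
\begin{equation*}
|\langle T_ig,g\rangle|\lessapprox\lambda^{-2}HZ_0+(Z_1/\lambda)^2\|P_\lambda g\|_2^2.
\end{equation*}
\end{lemma}

\begin{proof}[Proof (of Proposition~\ref{small sets})]
Sum these bounds to estimate $\|P_\lambda g\|_2^2=\langle P_\lambda g,g\rangle$. By \eqref{parameters}, the last term can be absorbed into the left-hand side. By duality, the supremum of $\|P_\lambda g\|_2^2$ over all admissible $g$ is $M(E)$.
\end{proof}

The rest of the section proves Lemma~\ref{five pieces}. The decay in \eqref{frequency bound} absorbs any factor $|k|^\varepsilon$ which arises from the divisor bound.

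\subsection*{Small moduli}
For $j\neq0$ one has $\sum_{q\leq X}(q,j)\lesssim_\varepsilon|j|^\varepsilon X$, while for $j=0$ the sum is at most $X^2$. Apply this with $j=|k|^2-N$ and $X=Z_0/R$. The case $j=0$ occurs for at most one $N$, and only if $k\in\cA_\lambda$. By \eqref{frequency bound}, the multiplier of $T_1$ is
\begin{equation*}
\lessapprox\lambda^{-2}\big(HZ_0+Z_0^2\chi_{\cA_\lambda}(k)\big).
\end{equation*}
This proves the lemma for $T_1$.

\subsection*{Large common factors}
For $j=|k|^2-N\neq0$,
\begin{equation*}
\sum_{\substack{q\leq X\\(q,N)>H^2}}(q,j)\leq X\sum_{d\mid j}\sum_{\substack{d'\mid N\\d'>H^2}}\frac{(d,d')}{d'}\lesssim_\varepsilon|jN|^\varepsilon X\min\Big\{1,\frac{(N,|k|^2)}{H^2}\Big\},
\end{equation*}
because $(d,d')$ divides both $N$ and $|k|^2$. If $k\neq0$, the sum over $N$ of the minimum is at most
\begin{equation*}
\sum_{l\mid|k|^2}\min\Big\{1,\frac l{H^2}\Big\}\Big(\frac{2H}l+1\Big)\lesssim_\varepsilon|k|^\varepsilon.
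\end{equation*}
Taking $X=Z_1/R$ and treating $j=0$ as before, the multiplier of $T_2$ is
\begin{equation*}
\lessapprox\lambda^{-2}\big(Z_1+HZ_1\chi_{\{0\}}(k)+Z_1^2\chi_{\cA_\lambda}(k)\big).
\end{equation*}
By \eqref{L1} and \eqref{parameters}, this proves the lemma for $T_2$.

For $T_3$ the kernel is estimated instead. Given $x$, $q$ and $R$, there are $O\big((1+qR/\lambda)^n\big)$ points $b\in\Z^n$ with $|x-b/q|\leq2R/\lambda$. For dyadic $Q$,
\begin{equation*}
\sum_N\sum_{\substack{Q\leq q<2Q\\(q,N)>H^2}}(q,N)^{1/2}\leq\sum_N\sum_{\substack{d\mid N\\d>H^2}}d^{1/2}\,\frac{2Q}d\lessapprox Q.
\end{equation*}
By \eqref{space bound} and \eqref{Kloosterman}, the kernel of $T_3$ is therefore $\lessapprox\lambda^{n-2}Z_1^{(3-n)/2}$. Since $Y^{n/2}=Z_1^{(n-1)/2}$, the bound \eqref{L1} gives $|\langle T_3g,g\rangle|\lessapprox\lambda^{-2}Z_1$. This suffices by \eqref{parameters}.

\subsection*{Small denominators}
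Fix $k\in\Z^n$. For a factorisation $q=dl$, the terms with $\den(b/q)\mid d$ sum to
\begin{equation*}
\Sigma(d,l,N):=\sum_{\den(b/q)\mid d}S(q,b,N)e(-b\cdot k/q)=\sideset{}{^*}\sum_{a\bmod q}e\Big(\frac{a(|k|^2-N)}q\Big)G_a,
\end{equation*}
where
\begin{equation*}
G_a:=l^{-n}\sum_{v\in\Z^n/l\Z^n}e\Big(\frac{a(d|v|^2+2k\cdot v)}l\Big).
\end{equation*}
Write $t:=(d,l)$ and $l=tl'$. The Gauss sum $G_a$ vanishes unless $t$ divides every coordinate of $2k$, and $|G_a|\leq(2/l')^{n/2}\lesssim(l')^{-2}$. The Cauchy--Schwarz inequality and Parseval's identity in $N$ modulo $q$ give
\begin{equation*}
\sum_N|\Sigma(d,l,N)|\lesssim\frac{\big(H(H+q)q\big)^{1/2}}{(l')^2}\lesssim\frac{H(dt)^{1/2}+H^{1/2}dt}{l'}.
\end{equation*}
For fixed $t$, the sum of this over $l'\leq2\lambda$ and over multiples $d\leq X$ of $t$ is $\lessapprox HX^{3/2}+H^{1/2}X^2$. There are $O_\varepsilon(|k|^\varepsilon)$ admissible values of $t$ if $k\neq0$, and at most $X$ if $k=0$.

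By M\"obius inversion, the sum over those $b$ with $\den(b/q)\leq X$ is
\begin{equation*}
\lessapprox\sum_{d\mid q,\ d\leq X}|\Sigma(d,q/d,N)|.
\end{equation*}
Take $X=Z_2/R\leq\lambda$. By \eqref{frequency bound}, the multiplier of $T_4$ is
\begin{equation*}
\lessapprox\lambda^{-2}\big(HZ_2^{3/2}+H^{1/2}Z_2^2\big)\big(1+\lambda\chi_{\{0\}}(k)\big).
\end{equation*}
By \eqref{L1} and \eqref{parameters}, this proves the lemma for $T_4$.

\subsection*{Overlap of the remaining pieces}
For dyadic $Q,R\geq1$ with $Z:=QR\leq\lambda^2$, let $\cN_{Q,R}(x)$ be the number of pairs $(q,b)\in\Z\times\Z^n$ such that
\begin{equation*}
Q\leq q<2Q,\qquad|x-b/q|\leq2R/\lambda,\qquad\den(b/q)>Z_2/R.
\end{equation*}
This defines a function on $\T^n$. The next lemma exploits the fact that it can only be large near rational subtori of small height.

\begin{lemma}\label{overlap lemma}
With the above notation,
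\begin{equation*}
\big\langle\cN_{Q,R}*|g|,|g|\big\rangle\lessapprox|E|\Big(\frac Z{Z_2}+\sum_{j=1}^nZ\Big(\frac Z\lambda\Big)^j\min\big\{1,\lambda^{j/n}Y^{-1/2}\big\}\Big).
\end{equation*}
\end{lemma}

Assume this for the moment. For each $q$,
\begin{equation*}
\sum_{N:\,(q,N)\leq H^2}(q,N)^{1/2}\leq\sum_{d\mid q,\ d\leq H^2}d^{1/2}\Big(\frac{2H}d+1\Big)\lessapprox H.
\end{equation*}
Hence, by \eqref{space bound} and \eqref{Kloosterman}, the kernel of $T_5$ is
\begin{equation*}
\lessapprox H\lambda^{n-2}\sum_{Q,R:\ Z_0/2<Z\leq\lambda^2}Z^{-\frac{n-1}2}(1+Z/\lambda)^{-2n}\cN_{Q,R}(x).
\end{equation*}
Apply Lemma~\ref{overlap lemma}, recalling that $|E|=\lambda^{-n}Y^{n/2}$. It suffices to show that the quantities
\begin{align*}
W_0(Z)&:=Y^{\frac n2}Z^{\frac{3-n}2}Z_2^{-1},\\
W_j(Z)&:=Y^{\frac n2}Z^{\frac{3-n}2}(Z/\lambda)^j\min\big\{1,\lambda^{j/n}Y^{-1/2}\big\},\qquad1\leq j\leq n,
\end{align*}
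are $O(Z_0)$ for $Z_0\leq Z\leq\lambda$. Larger values of $Z$ reduce to $Z=\lambda$ thanks to the factor $(1+Z/\lambda)^{-2n}$. First,
\begin{equation*}
W_0(Z)\leq W_0(Z_0)=Y^{1+\frac{n-3}2\eta-n\eta}\leq Z_0.
\end{equation*}
For $j\geq1$ the function $W_j$ is a monomial in $Z$, so only the endpoints need checking. The hypothesis $Y\leq\lambda^{\frac{n-3}{n-2}-\kappa}$ gives
\begin{align*}
W_j(\lambda)&\leq Y\big(Y^{n-2}\lambda^{3-n}\big)^{1/2}\leq Y\lambda^{-\kappa},\\
W_j(Z_0)&\leq Y^{1+n\eta}\big(Y\lambda^{-\frac{n-1}n}\big)^j\leq Y^{1+n\eta}\lambda^{-\frac2{n(n-2)}}.
\end{align*}
Since $Y\leq\lambda$, both are at most $Y^{1-\eta}=Z_0$ for small $\eta$. This proves Lemma~\ref{five pieces} for $T_5$.

It remains to prove Lemma~\ref{overlap lemma}, for which two facts from the geometry of numbers are needed. The first is that if a symmetric convex body contains a spanning set of points of a lattice, then the number of lattice points in it is at most a dimensional constant times its volume divided by the covolume. The second concerns the \emph{height} $\hgt(V)$ of a rational subspace $V\subseteq\R^n$, which is the covolume of $V\cap\Z^n$ in $V$.

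\begin{theorem}[Schmidt~\cite{Schmidt}]\label{Schmidt theorem}
For $G\geq1$, the number of rational subspaces of $\R^n$ of height at most $G$ is $O(G^n)$.
\end{theorem}

Of these subspaces, $O(G^{n-1})$ are orthogonal to a given $k\in\Z^n\setminus\{0\}$, uniformly in $k$. Indeed, deleting a coordinate in which $k$ is non-zero maps $k^\perp$ injectively to $\R^{n-1}$ and does not increase heights.

\begin{proof}[Proof (of Lemma~\ref{overlap lemma})]
Fix $x\in\R^n$ with $\cN_{Q,R}(x)>0$. Let $j+1$ be the dimension of the subspace of $\R^{n+1}$ spanned by the pairs counted. If $j=0$, then all the fractions $b/q$ coincide and each $q$ is a multiple of their denominator. In this case $\cN_{Q,R}(x)\leq2Z/Z_2$.

Suppose $j\geq1$. Let $\Lambda$ be the lattice of integer points in the span, and let $V$ be the $j$-dimensional space of those $y$ for which $(0,y)$ lies in the span. Choose $(d,b_0)\in\Lambda$ with $d>0$ minimal. Writing $\pi_V$ for orthogonal projection onto $V$, the map
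\begin{equation*}
(q,b)\mapsto\big(q,\pi_V(b-qx)\big)
\end{equation*}
takes $\Lambda$ injectively to a lattice in $\R\times V$ of covolume $d\hgt(V)$. The pairs counted map to a spanning subset of $[-2Q,2Q]\times B(0,4Z/\lambda)$, so
\begin{equation*}
\cN_{Q,R}(x)\lesssim\frac{Q(Z/\lambda)^j}{d\hgt(V)}.
\end{equation*}
In particular, $d\hgt(V)\leq\lambda^{O(1)}$. Moreover, each pair satisfies $b/q-b_0/d\in V$, and so $dx$ lies within $2dR/\lambda$ of $V+\Z^n$.

For dyadic $d_0,G\geq1$ put $\delta:=2d_0R/\lambda$ and $U:=Rd_0G$. Let $\Omega=\Omega(j,d_0,G)$ be the set of $x$ such that $dx$ lies within $\delta$ of $V+\Z^n$ for some $1\leq d\leq d_0$ and some $j$-dimensional rational subspace $V$ of height at most $G$. It has been shown that
\begin{equation*}
\cN_{Q,R}\lesssim\frac Z{Z_2}+\sum_{j=1}^n\ \sum_{d_0,G\leq\lambda^{O(1)}}\frac{Z(Z/\lambda)^j}U\,\chi_\Omega.
\end{equation*}
Since $U\geq1$, the lemma will follow from
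\begin{equation}\label{Omega}
\big\langle\chi_\Omega*|g|,|g|\big\rangle\lessapprox|E|\min\big\{1,U\lambda^{j/n}Y^{-1/2}\big\}.
\end{equation}

The left-hand side is at most $|E|$ by \eqref{L1}. One may therefore assume that $U\lambda^{j/n}Y^{-1/2}\leq1$, which forces $j<n$ and $U\leq\lambda$. Fix a radial Schwartz function $\Psi\geq\chi_{B(0,1)}$ on $\R^{n-j}$ with compactly supported Fourier transform. Given $V$, the lattice $\Gamma:=\pi_{V^\perp}(\Z^n)$ has covolume $\hgt(V)^{-1}$ in $V^\perp$, and its dual is $V^\perp\cap\Z^n$. By Poisson summation,
\begin{equation*}
\sum_{y\in\Gamma}\Psi\Big(\frac{\pi_{V^\perp}(dx)-y}\delta\Big)=\hgt(V)\,\delta^{n-j}\sum_{v\in V^\perp\cap\Z^n}\hat\Psi(\delta v)e(dv\cdot x).
\end{equation*}
Summing over $d$ and $V$ produces a trigonometric polynomial $\Phi\geq\chi_\Omega$ with frequencies of size $O(\lambda)$. A frequency $k\neq0$ receives contributions only from those $d$ which divide $k$ and those $V$ which are orthogonal to $k$. Theorem~\ref{Schmidt theorem} and the remark following it give
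\begin{equation*}
|\hat\Phi(k)|\lessapprox G^n\delta^{n-j}\lesssim U^n\lambda^{j-n}\quad(k\neq0),\qquad\hat\Phi(0)\lesssim d_0G^{n+1}\delta^{n-j}\lesssim U^{n+1}\lambda^{j-n}.
\end{equation*}
By Plancherel's theorem and \eqref{L1},
\begin{equation*}
\big\langle\Phi*|g|,|g|\big\rangle\lessapprox U^n\lambda^{j-n}(1+U|E|)\lesssim U^n\lambda^{j-n}=|E|\big(U\lambda^{j/n}Y^{-1/2}\big)^n.
\end{equation*}
This implies \eqref{Omega} and completes the proof.
\end{proof}

\end{document}
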